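\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,longtable,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Khat}{\widehat{K}}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\PGL}{PGL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

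\title{Algebraic quantum connections for Calabi-Yau threefolds and toroidal orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mirror symmetry predicts that the quantum connection of a Calabi-Yau threefold $X$ becomes algebraic after a change of variables. We give a geometric criterion for this that needs no GIT presentation, no $I$-function and no nefness. We embed $X$ as a divisor in several fourfolds without holomorphic $3$-forms, and ask that a positive combination of the normal bundles be big. The criterion applies to toroidal orbifolds with off-diagonal K\"ahler moduli. We prove that the quantum connection of the resolved $\Z_6$-I orbifold is algebraic, with regular singularities, in all $29$ K\"ahler moduli. For the rigid resolution of $E^3/\mu_3$ we prove the same in $32$ of the $36$ moduli, two more than the cubic sevenfold mirror accounts for.
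\end{abstract}
\maketitle

\section{Introduction}
\subsection{Mirror symmetry without a GIT presentation}
The genus-zero Gromov-Witten invariants of a Calabi-Yau threefold $X$ define a flat connection whose coefficients are formal power series in $h^{1,1}(X)$ variables. Mirror symmetry predicts that it is a Picard-Fuchs system in disguise. Part of this prediction makes sense even when no mirror is known: after a transcendental change of variables, the \emph{mirror map}, the connection should be defined on an algebraic variety of dimension $h^{1,1}(X)$, and it should have regular singularities there. We then call it \emph{algebraic} (Definition \ref{def:alg}). The usual way to prove this is to cut $X$ out of a GIT quotient or a Fano manifold and write down an $I$-function. The resulting family has one parameter for each divisor class of the ambient space.

Toroidal orbifolds (\cite{DHVW}) show the limits of that method. Let $E$ be the Fermat cubic curve. Silversmith (\cite{Sil}) proposed to develop mirror symmetry for toroidal orbifolds, and proved a mirror theorem and an LG/CY correspondence for $[E^3/\mu_3]$ in $4$ of its $36$ K\"ahler parameters. The mirror proposed by Candelas-Derrick-Parkes (\cite{CDP}) is a quotient of a cubic sevenfold, and has $30$ polynomial moduli. The six missing parameters are the off-diagonal entries of the Hermitian metric on $E^3$. They are carried by graphs of isomorphisms between the factors, which are not ambient divisors in the standard presentations.

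In this paper we replace one ambient space by several, none of which has to be positive. Fix a finite group $\Gamma$ of automorphisms of $X$, possibly trivial, and let $H=H^2(X,\Q)^\Gamma$. A \emph{cap} is a smooth projective $\Gamma$-fourfold $Y$ with $h^{3,0}(Y)=0$ that contains $X$ as a divisor. It is \emph{adapted} to $\omega\in H_\R$ if every class of $H_\R$ near $\omega$ extends to an invariant ample class on $Y$. We say that $X$ has \emph{enough rational curves} if the curve classes with nonzero genus-zero invariant span $H^\vee$. Our main result is:

\medskip
\noindent\textbf{Theorem \ref{thm:main}.} \emph{Suppose that $X$ has caps $Y_1,\dots,Y_s$ adapted to a common class, and that a positive combination of the normal bundles $N_{X/Y_i}$ is big. Then the differential invariants of the $\Gamma$-invariant quantum connection generate a field of transcendence degree at most $\dim H$. If $X$ has enough rational curves, this connection is algebraic over $\Q$, with regular singularities and quasi-unipotent local monodromy.}
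\medskip

The case of a single cap already gives the following.

\medskip
\noindent\textbf{Corollary.} \emph{Let $X$ be a Calabi-Yau threefold with enough rational curves. Suppose that $X$ is a divisor with big normal bundle in a smooth projective rationally connected fourfold $Y$, and that $H^2(Y,\Q)\to H^2(X,\Q)$ is onto. Then the quantum connection of $X$ is algebraic.}
\medskip

Now let $\zeta=e^{2\pi i/3}$. Let $X_3$ be the crepant resolution of $E^3/\langle(\zeta,\zeta,\zeta)\rangle$, known as the $Z$-manifold. Let $X_6$ be the crepant resolution of the $\Z_6$-I orbifold $E^3/\langle(\zeta,-\zeta,-\zeta)\rangle$ described in Section \ref{sec:targets}. For each we construct three caps, and obtain:

\medskip
\noindent\textbf{Theorem \ref{thm:toroidal}.} \emph{The quantum connection of $X_6$ is algebraic in all $29$ K\"ahler moduli. For $X_3$, the part invariant under $(\zeta,1,1)$ is algebraic; it has $32$ moduli. Both have regular singularities and quasi-unipotent local monodromy.}
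\medskip

Each case includes two off-diagonal moduli. The result for $X_3$ is not complete, since four moduli are still missing. Also, we prove that a Picard-Fuchs type system exists, but we do not construct a family of varieties having it as Gauss-Manin connection.

The proof of Theorem \ref{thm:main} has two steps.
\begin{enumerate}
\item By Iritani's blowup theorem, the quantum connection of $X$ is a summand of that of the conic bundle $\Bl_{X\times0}(Y\times\P^1)$. The $3$-form on $X$ singles this summand out, so it is defined over the fraction field of the Novikov ring. Its parameters have a pole where the two components of a singular conic have equal volume. This bounds the order of vanishing of a differential invariant in the direction of $N_{X/Y}$ (Corollary \ref{cor:ineq}).
\item The bounds from the different caps add up to a bound in an ample direction. Counting lattice points then bounds the transcendence degree.
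\end{enumerate}

For nef complete intersections in toric varieties and in Fano manifolds, algebraicity along the ambient classes follows from the mirror and quantum Lefschetz theorems (\cite{Giv,CG}). There are extensions to toric stacks and to non-convex complete intersections (\cite{CCIT,Wang}), and recent work on examples of generalized complete intersections (\cite{Kan}). Sheridan-Smith (\cite{SS}) proved homological mirror symmetry for $X_3$ with ambient K\"ahler classes. We know of no earlier result that covers the off-diagonal moduli of $X_3$ or $X_6$ together with the exceptional ones.

Our main external input is the theorem of Iritani (\cite{Iri,IriNotes}). Distinguishing summands of a quantum connection by their Hodge types is an idea of Katzarkov-Kontsevich-Pantev-Yu (\cite{KKPY}). The counting argument is Siegel's (\cite{Sie}), in the formal setting where Bruinier and Westerholt-Raum used it (\cite{BR}). Adding up normal bundles is suggested by the gluing picture of Doran-Harder-Thompson (\cite{DHT}). Regularity comes from Katz's theorem (\cite{Katz}); for other uses of reduction mod $p$ for quantum connections see \cite{BLP,PS}.

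\medskip
\noindent\textbf{Plan of the paper.} Section \ref{sec:background} sets up quantum connections and their invariants, and recalls the blowup theorem. Section \ref{sec:caps} gives two ways to modify caps. In Section \ref{sec:conic} we study the conic bundle attached to a cap, and in Section \ref{sec:main} we prove the main theorem. Section \ref{sec:toroidal} treats toroidal orbifolds. Section \ref{sec:notation} lists the notation.

\section{Background}\label{sec:background}
Throughout, $X$ is a smooth connected projective threefold over $\C$ with $K_X\cong\O_X$ and $H^1(X,\O_X)=0$, and $\Gamma$ is a finite group of automorphisms of $X$.

\subsection{The quantum connection}
Put
\[H=H^2(X,\Q)^\Gamma,\qquad V=H^{\mathrm{ev}}(X,\Q)^\Gamma,\qquad h=\dim H,\qquad n=\dim V=2h+2.\]
By hard Lefschetz, $H$ generates the ring $V=\bigoplus V^{2k}$. Let $M_X$ be the image of $H_2(X,\Z)$ in $H^\vee=V^4$. For $0\ne\beta\in M_X$, let $\GW_\beta$ be the sum of the unpointed genus-zero invariants of the curve classes mapping to $\beta$. We say that $X$ has \emph{enough rational curves} if the $\beta$ with $\GW_\beta\neq0$ span $H^\vee$.

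Let $M$ be a lattice with an injective homomorphism $\omega:M\to\R$, and let $S$ be a ring. We write $S((M))$ for the ring of series $\sum_{d\in M}c_dQ^d$, with $c_d\in S$, that have finitely many terms of $\omega$-degree below any given bound. It is a field if $S$ is. A nonzero series $x$ has a \emph{leading term}, the term of least $\omega$-degree, and we write $v(x)\in M$ for its exponent.

Choose an ample class $\omega\in H_\R$ that is injective on $M_X$, and let $L=\C((M_X))$. Let $\Lambda\subseteq L$ be the subring of series supported on the cone of curves. It does not depend on $\omega$, and the functions we construct will lie in its fraction field. For $a\in H$ put $\partial_aQ^\beta=(a\cdot\beta)Q^\beta$. We write $\partial_1,\dots,\partial_h$ for the derivations given by a basis $a_1,\dots,a_h$ of $H$. The quantum product on $V\otimes L$ is
\[a\star b=a\cup b+\sum_\beta\GW_\beta\,(a\cdot\beta)(b\cdot\beta)\,Q^\beta\,\beta\qquad(a,b\in H),\]
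and it equals the cup product in all other degrees. The \emph{$\Gamma$-invariant quantum connection} is $\nabla_a=\partial_a+a\star$.

\begin{Def}\label{def:alg}
The connection $\nabla$ is \emph{algebraic} if there are $z_1,\dots,z_h\in L$ with $\det(\partial_iz_j)\neq0$, and $w\in L^*$, with the following property. Let $D_1,\dots,D_h$ be the $L$-linear combinations of the $\partial_i$ with $D_iz_j=\delta_{ij}$. Then the iterated derivatives of $w^{-1/n}\cdot1$ under the $\nabla_{D_j}$ contain a basis of $V\otimes L(w^{1/n})$ in which the matrices of all $\nabla_{D_j}$ have entries algebraic over $\Q(z_1,\dots,z_h)$.
\end{Def}

These matrices define a flat connection on a variety \'etale over $\mathbb{A}^h_\Q$, which we call an \emph{algebraic model}. Statements about singularities and monodromy refer to this model. The $z_j$ play the role of the mirror map, and $w^{-1/n}$ that of the holomorphic period.

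\subsection{Differential invariants}\label{sec:invariants}
Let $K\supseteq\C$ be a field with commuting $\C$-derivations $\delta_1,\dots,\delta_h$. A \emph{pointed connection} over $K$ is an $n$-dimensional vector space $\V$ with a flat connection $\nabla$ and a line $K\Omega$, such that $\Omega,\nabla_{\delta_1}\Omega,\dots,\nabla_{\delta_h}\Omega$ are independent. The formal map
\begin{equation}\label{eq:taylor}
x=(x_1,\dots,x_h)\longmapsto\Big[\sum_I\frac{x^I}{I!}\nabla_\delta^I\Omega\Big]
\end{equation}
parametrizes a formal $h$-dimensional submanifold of $\P(\V)$, which does not depend on the generator $\Omega$. After choosing an isomorphism $\V\cong V\otimes K$, its $k$-jet is a $K$-point of the variety $\Jet_k$ of $k$-jets of $h$-dimensional submanifolds of $\P(V)$.

The quantum connection is pointed by $\Omega=1$, and gives points $p_k\in\Jet_k(L)$. Let $Z_k\subseteq\Jet_k$ be the smallest closed $\PGL(V)$-stable subvariety over $\C$ that contains $p_k$. It is irreducible. It is defined over $\Q$, because the coordinates of $p_k$ lie in $\Q((M_X))$, which is linearly disjoint from $\C$ over $\Q$. Every nonempty stable open subset of $Z_k$ contains $p_k$. In particular every invariant rational function on $Z_k$ is regular at $p_k$.

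\begin{Def}
The field $\I\subseteq\operatorname{Frac}\Lambda$ of \emph{differential invariants} is generated by the values $f(p_k)$, for $k\ge0$ and $f\in\C(Z_k)^{\PGL(V)}$.
\end{Def}

Let $\varphi:L\to\Khat$ be a $\C$-embedding into a field with commuting derivations $\delta_1,\dots,\delta_h$. Suppose that $\delta_i\circ\varphi=\sum_j\eta_{ij}\,\varphi\circ\partial_j$ for an invertible matrix $(\eta_{ij})$ over $\Khat$. The \emph{pullback} $\varphi^*\nabla$ is the pointed connection on $V\otimes\Khat$ given by the operators $\delta_i+\sum_j\eta_{ij}\varphi(a_j\star)$ and the vector $1$. Let $K\subseteq\Khat$ be a subfield containing $\C$ and stable under the $\delta_i$. We say that $\varphi^*\nabla$ \emph{descends to $K$} if it is isomorphic to the base change of a pointed connection over $K$.

\begin{lem}\label{lem:descend}
If $\varphi^*\nabla$ descends to $K$, then $\varphi(\I)\subseteq K$.
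\end{lem}
\begin{proof}
By the chain rule, the map \eqref{eq:taylor} for $\varphi^*\nabla$ is obtained from that for $\nabla$ by applying $\varphi$ and making an invertible change of the variables $x$. So its $k$-jet is $\varphi(p_k)$. By hypothesis this point is $\PGL(V)(\Khat)$-equivalent to a $K$-point $p_k'$. Hence $\varphi(f(p_k))=f(p'_k)\in K$ for every invariant $f$.
\end{proof}

\begin{prop}\label{prop:coordinates}
If $X$ has enough rational curves, there are $z_1,\dots,z_h\in\I$ with $\det(\partial_iz_j)\ne0$. They can be taken to be rational functions over $\Q$ in the matrix entries of the $a_i\star$ and their derivatives.
\end{prop}
\begin{proof}
The invariant functions defined over $\Q$ generate all invariant functions. So it suffices to show that no nonzero $a\in H\otimes L$ has $\partial_a\I=0$.

Adjoin to $L$ the coordinates of a variable $t\in H$ with $\partial_bt=b$. The constants of $L(t)$ are $\C$. Put
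\[J=e^tJ_0,\qquad J_0=1+\sum_\beta\GW_\beta\,Q^\beta(\beta-2[\mathrm{pt}]).\]
The linear map sending $1\mapsto J$, $b\mapsto\partial_bJ$ for $b\in H$, and $\gamma\mapsto e^t\gamma$ for $\gamma\in V^4\oplus V^6$, is invertible and takes $\nabla_b$ to $\partial_b$. Thus $p_k$ is equivalent to the $k$-jet $\tilde p_k$ of the submanifold parametrized by the Taylor series of $J$.

Suppose that $\partial_a\I=0$ with $a\neq0$. The tangent vector $\partial_a\tilde p_k$ to $Z_k$ is killed by the differentials of all invariant functions. By Rosenlicht's theorem (\cite{Ros}), these differentials cut out the tangent spaces to the orbits on a dense stable open set. Hence $\partial_a\tilde p_k=\Xi_k\cdot\tilde p_k$ for some $\Xi_k\in\mathfrak{sl}(V)\otimes L(t)$. We have $\Xi_k\ne0$, because $\partial_aJ$ is not proportional to $J$. The vector $\partial_a\tilde p_k$ slides the jet along the submanifold, so the vector field $\Xi_k$ is tangent to the submanifold to order $k$. Put
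\[\Theta(\Xi)=\Xi J\wedge J\wedge\partial_1J\wedge\dots\wedge\partial_hJ,\]
and let $\{\Xi^{(m)}\}$ be a basis of $\mathfrak{sl}(V)$. We have shown that for every $k$ the vectors $(\partial^I\Theta(\Xi^{(m)}))_{|I|\le k}$ are linearly dependent over $L(t)$. By the Wronskian criterion the $\Theta(\Xi^{(m)})$ are dependent over $\C$. That is, $\mathfrak{s}=\{\Xi\in\mathfrak{sl}(V_\C):\Theta(\Xi)=0\}$ is nonzero.

For $b\in H$, the substitution $t\mapsto t+b$ replaces $J$ by $e^bJ$. So $\mathfrak s$ is stable under conjugation by the commuting unipotent operators $e^b$, and it contains some $\Xi\ne0$ that commutes with all of them. Since $H$ generates $V$, this $\Xi$ is cup product by a class $c$. Its trace is zero, so $c=c_2+c_4+c_6$ with $c_k\in V^k_\C$. The equation $\Theta(\Xi)=0$ says that
\[cJ_0=\alpha J_0+uJ_0+\partial_uJ_0\]
for some $\alpha\in L(t)$ and $u\in H\otimes L(t)$. Degrees $0$ and $2$ give $\alpha=0$ and $u=c_2$. What remains is
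\[c_4+c_6=\sum_\beta\GW_\beta\,(c_2\cdot\beta)\,Q^\beta(\beta-2[\mathrm{pt}]).\]
Hence $c_4=c_6=0$, and $c_2\cdot\beta=0$ whenever $\GW_\beta\ne0$. So $c=0$, a contradiction.
\end{proof}

\subsection{The blowup theorem}
For a smooth projective variety $W$ and $\xi\in H^2(W)$, let $\partial_\xi$ multiply the Novikov monomial of a curve class $\gamma$ by $\xi\cdot\gamma$. The small quantum connection on $H^*(W)$ is $\partial_\xi+\hbar^{-1}\xi\star$.

Let $W$ be the blowup of a smooth projective variety $P$ along a smooth subvariety $X$ of codimension two. Let $\sE$ be the exceptional divisor and $\rho=c_1(N_{X/P})$. Let $Q_P$ be the Novikov variable of $P$. Send the monomial of a curve class $\gamma$ on $W$, with image $\bar\gamma$ on $P$, to $Q_P^{\bar\gamma}q^{-\sE\cdot\gamma}$. Send the monomial of a class $\beta$ on $X$ to $Q_P^\beta q^{-\rho\cdot\beta}$. We need the following case of \cite[Theorem 5.18]{Iri}, in which the parameter on $H^*(W)$ is set to zero.

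\begin{thm}[Iritani]\label{thm:iritani}
There are even classes $\tau\in H^*(P)$ and $\varsigma\in H^*(X)$ with coefficients in $\C[q^{\pm1}][[Q_P]]$, and an isomorphism $\Psi:H^*(W)\to H^*(P)\oplus H^*(X)$ with coefficients in $\C[q^{\pm1}][[Q_P]][[\hbar]]$, with the following properties.
\begin{enumerate}
\item $\Psi$ takes the small quantum connection of $W$ to the sum of the big quantum connections of $P$ and $X$, pulled back by $\tau$ and $\varsigma$.
\item At $Q_P=0$, and modulo $H^{\ge4}$, we have $\tau=0$ and $\varsigma=-q+\pi i\rho$.
\item $\Psi$ preserves the grading of cohomology by the difference of the two Hodge degrees.
\item $\tau$, $\varsigma$ and $\Psi$ are equivariant under automorphisms of $(P,X)$, acting on cohomology and on Novikov variables.
\end{enumerate}
\end{thm}

Part (3) is proved in \cite[Section 3]{IriNotes}, and part (4) holds for the same reason. Namely, the decomposition is determined from its initial value by a Birkhoff factorization of fundamental solutions (\cite[Section 5.8]{Iri}). The initial value is given by formulas that involve only restriction, pushforward and the Chern classes of $N_{X/P}$.

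\section{The caps $Y$}\label{sec:caps}
\begin{Def}
A \emph{cap} for $(X,\Gamma)$ is a smooth connected projective fourfold $Y$ with $h^{3,0}(Y)=0$, together with an action of $\Gamma$ and an equivariant embedding $X\subseteq Y$. We write $N_Y=c_1(N_{X/Y})\in H$. Let $\Amp(Y)\subseteq H_\R$ be the set of restrictions of invariant ample real classes on $Y$. The cap is \emph{adapted} to $\omega$ if $\omega$ is an interior point of $\Amp(Y)$.
\end{Def}

Equivalently, $\omega\in\Amp(Y)$ and $\NS(Y)^\Gamma_\Q\to H$ is onto. We do not assume that $X$ is anticanonical. So singularities away from $X$ do no harm: we remove them by an equivariant projective resolution that is an isomorphism over the smooth locus. An ample class stays ample after pulling back and subtracting a suitable small exceptional divisor, and its restriction to $X$ does not change.

\begin{lem}\label{lem:blowup}
Let $Y$ be a cap, and let $B\subseteq X$ be a nonzero invariant effective divisor. There is a cap $Y'\to Y$ with the following properties.
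\begin{enumerate}
\item $N_{Y'}=N_Y-B$, and the class $B$ extends to $\NS(Y')^\Gamma$.
\item If $\omega\in\Amp(Y)$, then $\omega-\epsilon B\in\Amp(Y')$ for all small $\epsilon>0$.
\item If $Y$ is adapted to $\omega$, then so is $Y'$.
\end{enumerate}
\end{lem}
\begin{proof}
Locally $B\subseteq Y$ is cut out by a regular sequence $(s,b)$, where $s$ defines $X$. So $\Bl_BY$ is locally $\{sv=bu\}\subseteq Y\times\P^1_{[u:v]}$. The strict transform of $X$ is the Cartier divisor $\{u=0\}\cong X$, and therefore $\Bl_BY$ is smooth along it. The exceptional divisor $G$ restricts to $B$ on $X$. Let $Y'$ be a resolution of $\Bl_BY$. Then (1) and (2) are immediate, and $h^{3,0}$ is a birational invariant.

For (3), let $\alpha$ be an invariant ample extension of $\omega$ to $Y$, and let $\tilde B$ be an invariant extension of the class $B$. For small $\epsilon>0$ the class $\alpha+\epsilon(\tilde B-G)$ is ample on $\Bl_BY$, and it restricts to $\omega$.
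\end{proof}

We call this operation \emph{blowing up the cap along $B$}. The next one produces caps for quotients.

\begin{lem}\label{lem:quotient}
Let $g$ be an automorphism of prime order of a smooth quasi-projective fourfold $Y$. Suppose that $g$ preserves a smooth projective divisor $A$, and that $A^g$ has codimension at least two in $A$. Suppose also that $g$ acts by a scalar on the normal bundle of each component of $Y^g$ that meets $A$. Let $Y'$ be obtained by blowing up these components and dividing by $g$. Then $A'=(\Bl_{A^g}A)/g$ is a smooth divisor in the smooth locus of $Y'$, and:
\begin{enumerate}
\item the pullback of $N_{A'/Y'}$ to $\Bl_{A^g}A$ is $N_{A/Y}$ minus the exceptional divisors over those components of $Y^g$ that are contained in $A$;
\item the exceptional divisor over a component $C$ of $Y^g$ restricts to the sum of the exceptional divisors of $A'$ over $C\cap A$.
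\end{enumerate}
\end{lem}
\begin{proof}
Linearize $g$ near a point of $A^g$, so that $A$ is a coordinate hyperplane. A fixed component is either transverse to $A$ or contained in it. In both cases the strict transform of $A$ is $\Bl_{A^g}A$, and it is transverse to the exceptional divisor. After the blowup, $g$ acts as a reflection in that divisor. The claims follow.
\end{proof}

\section{Quantum cohomology of the conic bundle}\label{sec:conic}
In this section $Y$ is a cap adapted to the class $\omega$ that defines $L$, and $N=N_Y$.

\subsection{Setup}
Let $W=\Bl_{X\times0}(Y\times\P^1)$, with projection $\pi:W\to Y$. Over a point of $X$ the fibre is $\ell_1\cup\ell_2$, where $\ell_1$ is exceptional. Let $U_1$ be the strict transform of $Y\times0$, and let $U_2=Y\times\infty$. These are disjoint sections, and $U_i\cdot\ell_j=\delta_{ij}$. The exceptional divisor is $\sE=U_2-U_1$. Put $D=\pi^*[X]$, so that the curves $\ell_2$ sweep out $D-\sE$. We have $c_1(W)=\pi^*c_1(Y)+U_1+U_2$.

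Let $M_Y$ be the image of $H_2(Y,\Z)$ in the dual of $\NS(Y)_\Q^\Gamma$. Since $Y$ is adapted, $M_X\subseteq M_Y$. We extend $\omega$ to an invariant ample class on $Y$, general enough to be injective on $M_Y$. To a curve class $\gamma$ on $W$ we attach the monomial $Q^{\pi_*\gamma}q_1^{U_1\cdot\gamma}q_2^{U_2\cdot\gamma}$. Define
\[R=\C[q_1^{\pm1},q_2]((M_Y)),\qquad K=\operatorname{Frac}R,\qquad \Khat=\big(\C(q_1)((q_2))\big)((M_Y)).\]
Then $R\subseteq K\subseteq\Khat$, and the derivations $\partial_\xi$, for $\xi\in\NS(W)^\Gamma_\Q$, act on all three.

The structure constants of the small quantum product of $W$ lie in $R$. Indeed, fix $\pi_*\gamma\in M_Y$ with $\gamma$ effective. Then $U_2\cdot\gamma\geq0$, the number $U_1\cdot\gamma$ is bounded below, and their sum is bounded above by the dimension axiom. We write ``at $Q=0$'' for the coefficient of $Q^0$ in a series supported on effective classes.

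\begin{lem}\label{lem:relations}
At $Q=0$ we have $U_1\star U_2=q_1q_2$ and $\sE\star U_2=q_2(D-\sE)$.
\end{lem}
\begin{proof}
Both cup products vanish. A class $\gamma=a\ell_1+b\ell_2$, with $a,b\ge0$, contributes
\[(\xi\cdot\gamma)(\xi'\cdot\gamma)\,q_1^aq_2^b\;\mathrm{ev}_*[\overline{\mathcal M}_{0,1}(W,\gamma)]^{\mathrm{vir}}\]
to $\xi\star\xi'$. This has codimension $2-a-b$, so $a+b\le2$. For $U_1\star U_2$ only $\ell_1+\ell_2$ contributes, and one fibre passes through a general point. For $\sE\star U_2$ only $\ell_2$ and $2\ell_2$ can contribute. Curves of class $2\ell_2$ miss a general point, so they give zero. The space $\overline{\mathcal M}_{0,1}(W,\ell_2)$ is the smooth divisor $D-\sE$, and it has the expected dimension.
\end{proof}

\subsection{The summand belonging to $X$}
Choose $\xi_1,\dots,\xi_h\in\pi^*\NS(Y)^\Gamma_\Q$ extending $a_1,\dots,a_h$, and put $\delta_i=\partial_{\xi_i}$.

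\begin{prop}\label{prop:summand}
There is an embedding $\varphi:L\to\Khat$ as in Section \ref{sec:invariants} such that:
\begin{enumerate}
\item $\varphi^*\nabla$ descends to $K$;
\item if $x\in L^*$ and $v(x)=\beta$, then the leading term of $\varphi(x)$ is $c\,(q_1-q_2)^{-N\cdot\beta}Q^\beta$ for some $c\in\C^*$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply Theorem \ref{thm:iritani} to $P=Y\times\P^1$. Here $\rho=N$, $q=q_1$, and the Novikov variable of $\P^1$ is $q_1q_2$. After mapping curve classes to $M_Y$, the class $\varsigma=\varsigma_0+\varsigma_2+\varsigma_4+\varsigma_6$ lies in $V\otimes\Khat$, and $\Psi$ is a $\Gamma$-equivariant isomorphism over $\Khat[[\hbar]]$. At $Q=q_2=0$ the class $\varsigma_2$ is constant. So
\[\varphi(Q^\beta)=Q^\beta q_1^{-N\cdot\beta}\exp(\varsigma_2\cdot\beta)\]
is defined, and has leading term $u_\beta Q^\beta$ for some nonzero $u_\beta\in\C(q_1)((q_2))$. This extends termwise to an embedding $\varphi:L\to\Khat$. Define $\eta_\xi\in H\otimes\Khat$ by $\partial_\xi\varphi(Q^\beta)=(\eta_\xi\cdot\beta)\varphi(Q^\beta)$. At $Q=0$ we have $\eta_{\xi_i}=a_i$, so the $\eta_{\xi_i}$ form a basis.

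On $X$, primary invariants of nonzero degree vanish unless all insertions are divisors. So the big quantum product at $\varsigma$ is the small product with $Q^\beta$ replaced by $\varphi(Q^\beta)$. The connection on the second summand is therefore
\begin{equation}\label{eq:summand}
\partial_\xi+\hbar^{-1}m_\xi\star,\qquad m_\xi=\lambda_\xi+\eta_\xi+(\text{classes of degree}\ge4),\qquad\lambda_\xi=\partial_\xi\varsigma_0.
\end{equation}
In particular, at $\hbar=0$ the map $\Psi$ takes $\xi\star$ to $m_\xi\star$ on this summand, and the only eigenvalue of $m_\xi\star$ is $\lambda_\xi$.

\medskip
\noindent\textbf{The eigenvalue.} At $Q=q_2=0$, Theorem \ref{thm:iritani}(2) shows that $\lambda_{\sE}=q_1$, and that $\sE\star$ is nilpotent on the first summand. So $\lambda_{\sE}$ is not an eigenvalue of $\sE\star$ on the first summand.

We have $h^{4,1}(Y)=h^{3,0}(Y)=0$, so $P$ has no cohomology of type $(k+3,k)$. Hence $\bigoplus_kH^{k+3,k}(W)=H^{4,1}(W)$ is a line. By Theorem \ref{thm:iritani}(3), $\Psi$ maps it onto $H^{3,0}(X)$. Thus $\sE\star$ acts on this constant line by $\lambda_{\sE}$. It follows that $\lambda_{\sE}\in R$.

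\medskip
\noindent\textbf{Proof of (1).} The space $H^{\mathrm{ev}}(W)^\Gamma\otimes K$ is the sum of the generalized $\lambda_{\sE}$-eigenspace of $\sE\star$ and a complementary stable subspace. The eigenspace lifts to a unique direct summand
\[\H\subseteq H^{\mathrm{ev}}(W)^\Gamma\otimes K[[\hbar]]\]
stable under $\hbar\partial_{\sE}+\sE\star$. To see this, write a lift as the graph of $T=\sum_{k\ge1}T_k\hbar^k$. Stability gives equations $A'T_k-T_kA=(\text{an expression in the earlier }T_j)$, where $A$ and $A'$ are the two blocks of $\sE\star$. Each has a unique solution, since $A$ and $A'$ have no common eigenvalue. Uniqueness also holds over $\Khat$. So $\Psi$ identifies $\H\otimes\Khat[[\hbar]]$ with $V\otimes\Khat[[\hbar]]$, carrying the connection \eqref{eq:summand}.

Consequently $\H$ is stable under every $\hbar\partial_\xi+\xi\star$, and taking traces at $\hbar=0$ gives $\lambda_\xi\in K$. The operators $\overline\nabla_\xi=\partial_\xi+\hbar^{-1}(\xi\star-\lambda_\xi)$ act on $\H[\hbar^{-1}]$, and they commute because $\lambda_\xi=\partial_\xi\varsigma_0$. Let $\H'$ be the smallest $K[[\hbar]]$-submodule that contains $\H$ and is stable under the $\overline\nabla_{\xi_i}$. We claim that
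\[\H'\otimes\Khat[[\hbar]]=\bigoplus_{k=0}^3\hbar^{-k}V^{2k}\otimes\Khat[[\hbar]].\]
By \eqref{eq:summand}, the right side is stable under the $\overline\nabla_{\xi_i}$. On its reduction modulo $\hbar$ they act as $\delta_i+\eta_{\xi_i}\star$. These operators generate the reduction from the vector $1$, because $H$ generates $V$. The claim follows from Nakayama's lemma.

The image of $\H$ in $\H'/\hbar\H'$ is a line, which becomes the span of $1$ over $\Khat$. So $\H'/\hbar\H'$ is a pointed connection over $K$ whose base change is $\varphi^*\nabla$.

\medskip
\noindent\textbf{Proof of (2).} We must compute $u_\beta$, so we work at $Q=0$. There the product on $V$ is the cup product, and $m_D=N$. Write $m_{U_i}=m_i=\lambda_i+\eta_i+\cdots$. Lemma \ref{lem:relations} gives
\[m_1m_2=q_1q_2,\qquad (m_2-m_1)(m_2+q_2)=q_2N.\]
Since $\lambda_2-\lambda_1=\lambda_{\sE}\ne0$, the degree zero parts give $\lambda_2=-q_2$ and $\lambda_1=-q_1$. The degree two parts then give
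\[\eta_2=\frac{q_2}{q_1-q_2}N,\qquad\eta_1=-\frac{q_1}{q_1-q_2}N.\]
Now $\partial_{U_i}=q_i\,\partial/\partial q_i$ and $\partial_{U_i}u_\beta=(\eta_i\cdot\beta)u_\beta$. So $u_\beta(q_1-q_2)^{N\cdot\beta}$ is constant.
\end{proof}

\begin{cor}\label{cor:ineq}
Let $x_1,\dots,x_m\in\varphi^{-1}(K)$. There is a constant $C$ such that
\[N\cdot v\big(f(x_1,\dots,x_m)\big)\le Ck\]
for every complex polynomial $f$ of degree at most $k$ with $f(x_1,\dots,x_m)\neq0$.
\end{cor}
\begin{proof}
Let $d\in R$ be a common denominator of the $\varphi(x_i)$. Let $C$ be the order of vanishing of its leading coefficient along $q_1=q_2$. The element $d^k\varphi(f(x))$ lies in $R$, so its leading coefficient has no pole along $q_1=q_2$. By Proposition \ref{prop:summand}(2), the order of that coefficient is $Ck-N\cdot v(f(x))$.
\end{proof}

\section{The algebraicity theorem}\label{sec:main}
\begin{thm}\label{thm:main}
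Let $Y_1,\dots,Y_s$ be caps for $(X,\Gamma)$ adapted to a common class. Suppose that $\sum r_iN_{Y_i}$ is big for some positive rational numbers $r_i$. Then:
\begin{enumerate}
\item $\I$ has transcendence degree at most $h$ over $\C$;
\item if $X$ has enough rational curves, the $\Gamma$-invariant quantum connection is algebraic, with regular singularities and quasi-unipotent local monodromy.
\end{enumerate}
\end{thm}
\begin{proof}
Being adapted is an open condition. So we may assume that the common class $\omega$ is injective on $M_X$, and use it to define $L$.

\medskip
\noindent\textbf{Reduction to the ample case.} By Kodaira's lemma and averaging over $\Gamma$, we can write $\sum r_iN_{Y_i}=\alpha+eB$. Here $\alpha\in H$ is ample, $B$ is a nonzero invariant effective divisor, and $e>0$ is rational. Take an integer $m>e/r_1$, and let $Y_0$ be the blowup of the cap $Y_1$ along $mB$. By Lemma \ref{lem:blowup} it is adapted to $\omega$, and
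\[\frac emN_{Y_0}+\Big(r_1-\frac em\Big)N_{Y_1}+\sum_{i>1}r_iN_{Y_i}=\alpha.\]
So we may assume that $\sum r_iN_{Y_i}=\alpha$ is ample.

\medskip
\noindent\textbf{Counting.} Let $\varphi_i:L\to\Khat_i\supseteq K_i$ be given by Proposition \ref{prop:summand} for $Y_i$, and consider the field
\[\K=\operatorname{Frac}\Lambda\cap\bigcap_i\varphi_i^{-1}(K_i).\]
It contains $\I$, by Lemma \ref{lem:descend}. We show that its transcendence degree is at most $h$.

Let $x_1,\dots,x_m\in\K$ be algebraically independent, and let $d\in\Lambda$ be a common denominator. Let $f$ be a nonzero polynomial of degree at most $k$, and put $\beta=v(f(x))$. Then $\beta+kv(d)$ lies in the cone of curves. Summing Corollary \ref{cor:ineq} over the caps gives $\alpha\cdot\beta\le C'k$, with $C'$ independent of $f$ and $k$. By Kleiman's criterion, the part of the closed cone of curves where $\alpha\le1$ is compact. So there are only $O(k^h)$ possibilities for $\beta$.

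A finite-dimensional complex subspace of $L$ has a basis with distinct leading exponents. Hence $\binom{k+m}{m}=O(k^h)$, and $m\le h$. This proves (1).

\medskip
\noindent\textbf{The algebraic model.} Now assume that $X$ has enough rational curves. Take $z_1,\dots,z_h\in\I$ as in Proposition \ref{prop:coordinates}. They form a transcendence basis of $\K$. The dual derivations $D_j$ commute, since their brackets are combinations of the $\partial_i$ that kill every $z_j$.

The derivatives of $1$ of order at most $k$ span $V^{\le2k}\otimes L$. Choose a set $\mathscr S$ of $n$ multi-indices such that, for every $k$, the vectors $\nabla_D^I1$ with $I\in\mathscr S$ and $|I|\le k$ form a basis of this subspace. For a generator $\Omega$ of the line $L\cdot 1$, define $\theta_j\in L$ by
\[\nabla_{D_j}\Big(\bigwedge_{I\in\mathscr S}\nabla_D^I\Omega\Big)=n\theta_j\bigwedge_{I\in\mathscr S}\nabla_D^I\Omega.\]
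Let $A_j$ be the matrix of $\nabla'_j=\nabla_{D_j}-\theta_j$ in the basis $\{(\nabla')^I\Omega\}_{I\in\mathscr S}$.

The $A_j$ do not depend on $\Omega$. Indeed, replacing $\Omega$ by $f\Omega$ multiplies the wedge product by $f^n$. It therefore replaces $\nabla'_j$ by $f\nabla'_jf^{-1}$, and multiplies each basis vector by $f$.

The same construction can be made in the pointed connection over $K_i$ from Proposition \ref{prop:summand}(1). The $\varphi_i(z_j)$ lie in $K_i$, so the combinations of $\delta_1,\dots,\delta_h$ dual to them have coefficients in $K_i$, and they restrict to the $D_j$ on $L$. The resulting matrices are the $\varphi_i(A_j)$. Hence the entries of $A_j$ lie in $\K$, and so they are algebraic over $\C(z_1,\dots,z_h)$. They also lie in $\Q((M_X))$, as do the $z_j$. By linear disjointness they are algebraic over $\Q(z_1,\dots,z_h)$.

Take $\Omega=1$, and let $w$ be the determinant of the vectors $\nabla_D^I1$ in a basis of $V$. Since $a\star$ has trace zero, $\theta_j=D_jw/(nw)$. So $A_j$ is the matrix of $\nabla_{D_j}$ in the basis $\{\nabla_D^I(w^{-1/n})\}$. This shows that $\nabla$ is algebraic.

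\medskip
\noindent\textbf{Regularity.} The matrices $a_i\star$ have bounded denominators, by the integrality of Gopakumar-Vafa invariants (\cite{IP}). A nonzero series becomes a unit once its leading coefficient is inverted. So for $S=\Z[1/m]$, with $m$ sufficiently divisible, the $z_j$ and the entries of the $A_j$ lie in $S((M_X))$, and $w$ and $\det(\partial_iz_j)$ are units there. Let $\O$ be the $S$-algebra generated by the $z_j$ and the entries of the $A_j$. After inverting one element of $\O$ and enlarging $m$, we may assume that $\O$ is \'etale over $S[z_1,\dots,z_h]$ and is still contained in $S((M_X))$. By linear disjointness $\O\otimes\C$ is a domain, so $\O/p$ is a domain for almost all primes $p$.

For such $p$, the map $\O/p\to\mathbb F_p((M_X))$ commutes with the $D_j$. The images of the $z_j$ are algebraically independent, because $D_iz_j=\delta_{ij}$ and $\mathbb F_p$ is perfect. So the map is injective, and we may compute $p$-curvature in $\mathbb F_p((M_X))$. There $\nabla$ preserves the filtration by the subspaces $V^{\ge2k}$ and is trivial on the graded pieces, so its $p$-curvature is nilpotent. Twisting by $dw/(nw)$ does not change the $p$-curvature when $p\nmid n$.

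Thus the algebraic model has nilpotent $p$-curvature for almost all $p$. Katz (\cite[Theorem 13.0]{Katz}) proved that such a connection on a curve has regular singularities and quasi-unipotent local monodromy. Applying this to every curve in the model finishes the proof.
\end{proof}

\section{Toroidal orbifolds}\label{sec:toroidal}
\subsection{The targets $X_3$ and $X_6$}\label{sec:targets}
Let $E=\{x_0^3+x_1^3+x_2^3=0\}\subseteq\P^2$, with origin $0=[0:1:-1]$. Let $\zeta$ act by scaling $x_0$. The involution $-1$ of $E$ exchanges $x_1$ and $x_2$. Write $(u_1,u_2,u_3)$ for points of $A=E^3$.

Let $X_3$ be the quotient by the diagonal $\mu_3$ of the blowup of $A$ at its $27$ fixed points. It contains $27$ exceptional planes $P_f$, one for each fixed point $f$. Every rational divisor class on $A$ is $\mu_3$-invariant, and we identify it with the class it induces on $X_3$. We call these classes \emph{Hermitian}. Let $e_j$ be the class of $\{u_j=0\}$, and let $\Delta_i$ be the class of $\{u_2=\zeta^iu_3\}$. For $X_3$ we take $\Gamma$ to be generated by $\sigma=(\zeta,1,1)$. Then $H$ has the basis
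\[e_1,\ e_2,\ e_3,\ \Delta_1,\ \Delta_2,\ \{P_f\},\]
and $h=32$.

Let $\iota=(1,-1,-1)$. The $2$-torsion points of $E^2=\{(u_2,u_3)\}$ form six $\mu_3$-orbits. One is $\{0\}$. The other five have three points each: they are the sets $S_2,S_3,T_0,T_1,T_2$ of nonzero $2$-torsion points on the curves $\{u_2=0\}$, $\{u_3=0\}$ and $\{u_2=\zeta^iu_3\}$. The fixed locus of $\iota$ on $X_3$ consists of nine disjoint curves:
\begin{itemize}
\item the rational curve coming from $E\times\{0\}$;
\item five elliptic curves, coming from the other five orbits;
\item one line in each of the three planes $P_{(f_1,0,0)}$.
\end{itemize}
Let $X_6$ be the quotient by $\iota$ of the blowup of these curves. It is a projective crepant resolution of $A/\langle(\zeta,-\zeta,-\zeta)\rangle$. We write $G_S$ for its exceptional divisor over an orbit $S$. For $X_6$ we take $\Gamma$ trivial. Then $H$ is spanned by the five Hermitian classes above, the $15$ images of the planes, and the nine new divisors. So $h=29$.

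In both cases $u_1$ defines a fibration $X\to E/\mu_3=\P^1$, with fibre class $F=3e_1$ and three special fibres. We call the components of the special fibres \emph{vertical}. Every exceptional divisor other than the six $G_S$ is vertical. The general fibre is $E^2$ for $X_3$, and the Kummer surface of $E^2$ for $X_6$.

\subsection{Constructing the caps}
\begin{lem}\label{lem:cap1}
Let $X$ be $X_3$ or $X_6$, and let $\omega\in H$ be ample. There is a cap $Y_1$ with $N_{Y_1}=F$ that is adapted to $\omega+kF$ for all large $k$.
\end{lem}
\begin{proof}
The curve $E$ is the triple cover $x_0^3=l_0l_1l_2$ of a line $\ell$. Embed $\ell$ in $\P^2$, and extend the $l_a$ to three independent linear forms. Let $U\subseteq\P^2$ be the complement of the three points where two of them vanish, so that $\ell\subseteq U$. Let $\Sigma\to U$ be the cover with the same equation. It is a smooth rational surface containing $E$, and $\zeta$ acts on it.

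Apply Lemma \ref{lem:quotient} to the diagonal $\mu_3$ acting on $A\subseteq\Sigma\times E^2$. There are $27$ fixed curves $\{l_a=0\}\times\{\mathrm{pt}\}$, and each meets $A$ transversely in one point. For $X_6$, apply the lemma again, to $\iota$. Its fixed components are six surfaces, coming from $\Sigma$ times the six orbits, and one $\P^1$-bundle over each curve $\{l_a=0\}$. Each of them meets $X_3$ transversely in one of the nine curves.

In both cases we obtain a smooth $\Gamma$-fourfold $Y^\circ$, projective over $U$, in which $X$ is the preimage of $\ell$. So the normal bundle is $F$. Each exceptional divisor of $X$ extends to $Y^\circ$, and so do $e_1$ and all classes from $E^2$. Hence all of $H$ extends.

An invariant extension of $\omega$ is relatively ample over some open set $U'\supseteq\ell$. Use a multiple of it to embed $Y^\circ|_{U'}$ equivariantly in a projective scheme over $\P^2$. Take the closure, and resolve. The result $Y_1$ has a relatively ample invariant class that extends $\omega$, so $\omega+kF\in\Amp(Y_1)$ for large $k$. Divisors extend from $Y^\circ|_{U'}$ to $Y_1$ by taking closures. Finally $Y_1$ is dominated by the product of a rational surface and $E^2$, so $h^{3,0}(Y_1)=0$.
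\end{proof}

\begin{lem}\label{lem:cap23}
Let $X$ be $X_3$ or $X_6$. There are an ample class $\omega\in H$ and caps $Y_2,Y_3$, adapted to $\omega+kF$ for all $k\ge0$, such that $N_{Y_2}+N_{Y_3}$ is big on the general fibre of $X\to\P^1$.
\end{lem}
\begin{proof}
For $j=2,3$, start from the fourfold obtained from $A$ by replacing the $j$th factor with $\P^2$. It has no $3$-forms, and $A$ has normal bundle $9e_j$ in it. The $\mu_3$-fixed components that meet $A$ are copies of the line $\{x_0=0\}$, and they are transverse to $A$. Lemma \ref{lem:quotient}, followed by a resolution equivariant for $\sigma$ and $\iota$, gives a cap $Y_j'$ for $X_3$ with normal bundle $9e_j$. The classes $e_1,e_2,e_3$ extend to it. For small $\epsilon>0$, the class $\omega_0=e_1+e_2+e_3-\epsilon\sum P_f$ lies in both $\Amp(Y_2')$ and $\Amp(Y_3')$.

All the caps below map to $E/\mu_3$ by $u_1$, so $F$ extends to a nef class on them. It therefore suffices to make them adapted to a common rational class $\omega$. On $E^2$ put
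\[\vartheta=9e_2+9e_3-2\Delta_1-2\Delta_2.\]
The four curves have square zero, $e_2\cdot e_3=e_j\cdot\Delta_i=1$, and $\Delta_1\cdot\Delta_2=3$. Hence
\[\vartheta^2=162-144+24=42,\qquad\vartheta\cdot e_2=5.\]

\medskip
\noindent\textbf{The case $X_3$.} Let $B_i$ be the strict transform of the image of $\{u_2=\zeta^iu_3\}$. Blow up both caps along the $27$ planes, then along $B_1$ and $B_2$, in the same order. These divisors are $\sigma$-invariant. By Lemma \ref{lem:blowup}, all of $H$ extends to the resulting caps $Y_j$. Both are adapted to a class obtained from $\omega_0$ by subtracting small multiples of these divisors. On the general fibre $N_{Y_j}=9e_j-\Delta_1-\Delta_2$. The sum is $\vartheta$, which is big.

\medskip
\noindent\textbf{The case $X_6$.} Apply Lemma \ref{lem:quotient} to $\iota$ acting on $X_3\subseteq Y'_j$, and resolve. By part (2) of that lemma, $\omega_0$ minus a small multiple of the sum of the nine new divisors extends to an ample class on both caps.

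We compute on the blowup of $E^2$ at its $2$-torsion points, which is a double cover of the general fibre. Let $\fe_S$ be the sum of the exceptional curves over an orbit $S$. Then $G_S$ pulls back to $2\fe_S$. The strict transform $B_i\subseteq X_6$ of the image of $\{u_2=\zeta^iu_3\}$ pulls back to $\Delta_i-\fe_0-\fe_{T_i}$.

Take $j=2$. On $\P^2$ the involution fixes the point $0$ and the line $\{x_1=x_2\}$, which meets $E$ in its three points of order two. So the $\iota$-fixed locus of $Y_2'$ has four components that meet the general fibre of $X_3$. The two that come from the point $0$ lie in $X_3$, and give the divisors $G_0$ and $G_{S_2}$. The two that come from the line are transverse to $X_3$. Up to vertical divisors, they give $G_{S_3}$ and $G_{T_0}+G_{T_1}+G_{T_2}$. The normal bundle pulls back to $9e_2-\fe_0-\fe_{S_2}$. The case $j=3$ is the same with $S_2$ and $S_3$ exchanged.

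Now blow up both caps along every vertical divisor, and then along $B_1,B_2,G_{T_1},G_{T_2}$, in the same order. All of $H$ extends to the resulting caps $Y_j$, and they are adapted to a common class. The normal bundle $N_{Y_j}$ pulls back to
\[9e_j-\Delta_1-\Delta_2+\fe_0-\fe_{S_j}-\fe_{T_1}-\fe_{T_2}.\]
The sum of the two is the effective class $2\fe_0$ plus
\[\vartheta-\fe_{S_2}-\fe_{S_3}-2\fe_{T_1}-2\fe_{T_2}.\]
The last class has square $42-6-24=12>0$, and degree $5$ against the nef class $e_2$. So it is big.
\end{proof}

\subsection{Rational curves}
We use three standard facts about a curve class on a Calabi-Yau threefold. If its space of genus-zero stable maps is finite and nonempty, the invariant is positive. If that space parametrizes the lines in a plane, the invariant is $3$. If it parametrizes the fibres of a $\P^1$-bundle over $\P^1$, the invariant is $-2$.

\begin{lem}\label{lem:curves}
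Both $X_3$ and $X_6$ have enough rational curves.
\end{lem}
\begin{proof}
Let $a\in H$ vanish on every $\beta$ with $\GW_\beta\ne0$. We show that $a=0$.

Let $C\subseteq A$ be either $E\times0\times0$ or an elliptic subgroup of $0\times E^2$. It is the kernel of a semipositive Hermitian class in $H$. So an effective $1$-cycle on $A$ with the same degrees as $mC$ against the Hermitian classes in $H$ is a sum of $m$ translates of $C$.

\medskip
\noindent\textbf{The case $X_3$.} A line in $P_f$ has invariant $3$, so $a$ is Hermitian. There are nine $\mu_3$-invariant translates of $C$. They give nine rational curves in $X_3$, all of the same $\omega_0$-degree. Let $\beta\in M_X$ be the class of one of them. The cycle of a stable map of class $\beta$ pulls back to one invariant translate of $C$. By degree, the map has no exceptional components. So there are finitely many such maps, and $\GW_\beta>0$. Thus $a\cdot C=0$ for all $C$, and $a=0$.

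\medskip
\noindent\textbf{The case $X_6$.} Write $a=b+\sum c_GG$, where $b$ comes from $X_3/\iota$ and $G$ runs over the nine new divisors. Four of these are ruled over rational curves. Their fibres have invariant $-2$, so their coefficients $c_G$ vanish.

The $27$ planes give twelve planes in $X_6$, whose lines have invariant $3$, and three ruled surfaces. Each ruled surface resolves a cone $\P^2/\iota=\P(1,1,2)$ in $X_3/\iota$. The rulings are the only curves of minimal degree on this cone, so they are the only curves in their class on $X_6$, and the invariant is $-2$. None of these lines and rulings meets the five divisors $G_S$ with $S\ne\{0\}$. It follows that $b$ is Hermitian.

Let $C\subseteq0\times E^2$. It has three translates invariant under $(\zeta,-\zeta,-\zeta)$, one in each special fibre. They give three rational curves in $X_6$, permuted by translations of $u_1$. We argue as before, using an ample class invariant under these translations, and find that their classes have positive invariant. Each meets exactly one of the five divisors $G_S$, namely the one with $S=C[2]\smallsetminus0$, and it meets it once. Hence
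\[\tfrac16\,b\cdot C+c_{G_S}=0.\]
So $b\cdot C$ takes only finitely many values as $C$ varies. A nonzero Hermitian form is unbounded on primitive vectors, so $b$ vanishes on $0\times E^2$. All five orbits $S$ occur, so every $c_G$ vanishes. Thus $a$ is a multiple of $F$.

Finally, let $f\neq0$ be a $\zeta$-fixed point of $E^2$. The curve $E\times\{f\}$ gives a section of $X_6\to\P^1$ that meets three of the twelve planes. The cycle of a stable map in its class pulls back to $E\times\{f'\}+E\times\{-f'\}$ for some $\zeta$-fixed point $f'$. Every exceptional curve has intersection number divisible by $3$ with each of the twelve planes, and this forces $f'=\pm f$. So the section is the only stable map in its class. Its invariant is positive, and therefore $a=0$.
\end{proof}

\begin{thm}\label{thm:toroidal}
The quantum connection of $X_6$, in all $29$ K\"ahler moduli, is algebraic. So is the $\sigma$-invariant quantum connection of $X_3$, which has $32$ moduli. Both have regular singularities and quasi-unipotent local monodromy.
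\end{thm}
\begin{proof}
Take $\omega$, $Y_2$ and $Y_3$ from Lemma \ref{lem:cap23}, and then $Y_1$ from Lemma \ref{lem:cap1}. All three caps are adapted to $\omega+kF$ for large $k$. Since $N_{Y_2}+N_{Y_3}$ is big on the general fibre, the class $rN_{Y_1}+N_{Y_2}+N_{Y_3}$ is big for large $r$. Now apply Theorem \ref{thm:main} and Lemma \ref{lem:curves}.
\end{proof}

\begin{rem}
We do not know whether the quantum connection of $X_3$ is algebraic in all $36$ moduli. The four missing classes can be added to the caps by blowing up more graphs. This lowers the normal bundles, and we have found no choice for which their sum stays big.
\end{rem}

\section{Notation table}\label{sec:notation}
\begin{longtable}{p{3.2cm}|p{11.5cm}}
Notation&Description\\\hline
$\Amp(Y)$&Restrictions to $X$ of invariant ample classes on $Y$\\
$e_j,\Delta_i$&Classes of $\{u_j=0\}$ and $\{u_2=\zeta^iu_3\}$\\
$\sE,U_1,U_2$&Exceptional divisor and two sections of $W$\\
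$F$&Fibre class of $X_3$ or $X_6$ over $\P^1$\\
$\varphi$&Embedding $L\to\Khat$ attached to a cap\\
$\GW_\beta$&Genus-zero invariant of class $\beta\in M_X$\\
$H,h$&$H^2(X,\Q)^\Gamma$ and its dimension\\
$\I$&Field of differential invariants\\
$\Lambda,L$&Novikov ring and Novikov field of $X$\\
$M_X,M_Y$&Lattices of curve classes\\
$N_Y$&First Chern class of the normal bundle of $X$ in $Y$\\
$R,K,\Khat$&Coefficient ring for $W$, its fraction field, and an extension\\
$V,n$&$H^{\mathrm{ev}}(X,\Q)^\Gamma$ and its dimension\\
$v(x)$&Leading exponent of a series\\
$W$&$\Bl_{X\times0}(Y\times\P^1)$
\end{longtable}

\end{document}
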